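\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}

\begin{document}
\title{On the Hodge theory of a Hamiltonian torus action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hodge theory of a compact connected Hamiltonian torus space is governed by its one-skeleton. Suppose that the components of the one-skeleton are K\"ahler, compatibly along the fixed point set. Then the manifold, and the reduced space over every chamber of the momentum polytope, have Hodge structures that satisfy the hard Lefschetz theorem and the Hodge--Riemann relations, and the Duistermaat--Heckman measure is log-concave. There is no restriction on the dimension, the complexity or the fixed point set. A cohomological form of the theorem applies to all complexity one spaces, to all multiplicity-free spaces, and to actions with isolated fixed points at which no four weights are collinear. The proof rests on a convexity theorem for the part of the momentum polytope over which the Hodge--Riemann relations hold.
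\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let a torus $T\neq 1$ act effectively on a compact connected symplectic manifold $(M,\omega)$, with momentum map $\mu$. The image $\Delta$ of $\mu$ is a convex polytope \cite{At82,GS82}, and its regular values fall into convex chambers whose faces form a polyhedral complex \cite{Liu26,Mol26}. Over each chamber the reduced spaces $M_x$ are diffeomorphic orbifolds, with symplectic class depending affinely on $x$ \cite{DH82}.

If the action preserves a K\"ahler structure, much more is true. The cohomology of $M$ and of each $M_x$ has a Hodge structure satisfying the hard Lefschetz theorem and the Hodge--Riemann relations, and Graham \cite{Gra96} deduced that the Duistermaat--Heckman measure is log-concave. Ginzburg and Knutson conjectured log-concavity for all Hamiltonian actions, but Karshon \cite{Kar96} found a counterexample, and hard Lefschetz can fail too \cite{Cho16}. Even with isolated fixed points there need not be an invariant K\"ahler structure \cite{Tol98,Woo98,GKZ20}.

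In this paper we show that these consequences of the K\"ahler condition only require it on a very small part of $M$. By a \textbf{branch} we mean a connected component of the fixed point set of a codimension-one subtorus, on which $T$ acts non-trivially. The union of the branches is the one-skeleton.

\begin{theorem}\label{thm:kahler}
Suppose that every branch carries a $T$-invariant complex structure compatible with $\omega$, and that two branches induce the same complex structure on any component of $M^T$ that they share. Then:
\begin{itemize}
\item[(a)] $H^*(M;\R)$ has a Hodge structure for which $[\omega]$ is of type $(1,1)$ and satisfies the hard Lefschetz theorem and the Hodge--Riemann relations;
\item[(b)] the same holds for $M_x$, for every regular value $x\in\Delta$;
\item[(c)] the Duistermaat--Heckman measure is log-concave.
\end{itemize}
\end{theorem}

In particular, the even and the odd Betti numbers of these spaces are unimodal. We in fact prove a purely cohomological version, Theorem \ref{thm:main}. Its hypothesis holds automatically in the following cases.

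\begin{theorem}\label{thm:applications}
Conclusions (a), (b) and (c) also hold if
\begin{itemize}
\item[(i)] $\dim M=2\dim T+2$, that is, the action has complexity one; or
\item[(ii)] $M^T$ is finite and no four weights at a fixed point (counted with multiplicity) lie on one line through the origin; or
\item[(iii)] $T$ is a maximal torus of a compact connected Lie group for which $M$ is a multiplicity-free Hamiltonian space.
\end{itemize}
\end{theorem}

Log-concavity was known in complexity one \cite{Gra96,CK12}, and in complexity two when the reduced spaces have $b^+=1$ \cite{Lin08}. Theorem \ref{thm:kahler} and cases (ii) and (iii) allow any complexity. Karshon asked whether isolated fixed points force hard Lefschetz, and Tolman asked whether they force unimodality \cite[Problems 4.2, 4.3]{BIRS}. The closest published results on these questions are hard Lefschetz for certain six-dimensional GKM manifolds \cite{CK13}, and unimodality in dimensions eight and ten \cite{Luo12,CK14,Cho26}. See \cite{Cho26} for further partial results, and \cite{Lindsay25} for odd Betti numbers in dimension at most ten. Case (ii) answers both questions for a class of spaces, of all dimensions, that contains the GKM manifolds. We do not answer them in general: for a circle action the only branch is $M$ itself. Our results say rather that any failure of (a), (b) or (c) is already visible on the one-skeleton.

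The proof is a kind of Hartogs principle, and the essential case is $\dim T=2$. We show that the set of points of $\Delta$ over which the Hodge--Riemann relations hold has convex components, even though the reduced spaces change topology from chamber to chamber. By hypothesis this set contains a collar of $\partial\Delta$. Since the boundary of a polygon is connected, the set is the whole interior.

Several ingredients are borrowed. For a fixed cohomology ring the convexity is a theorem of Kashiwara and Kawai \cite{KK87}. The passage from local to global convexity follows the argument used in \cite{Mol26} for the convexity of strata, which is credited there to Meinrenken. Carrying the Hodge--Riemann relations across walls goes back to McMullen \cite{McM93}, and the description of wall crossing by blow-ups to Guillemin and Sternberg \cite{GS89}.\\

\textbf{\underline{Outline of the paper:}} Section \ref{sec:pol} describes how the Hodge--Riemann relations behave under deformations, cuts and blow-ups. In Section \ref{sec:ham} we state the general theorem, truncate the reduced spaces near the one-skeleton, and find one truncation that serves all chambers around a given point. This gives the convexity, and then the theorem. Section \ref{sec:app} contains the proofs of Theorems \ref{thm:kahler} and \ref{thm:applications}.

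\section{Polarizations, cuts and blow-ups}\label{sec:pol}
Cohomology has real coefficients, and orbifolds may be disconnected or empty. We use the standard results on Hamiltonian torus actions for orbifolds as well; see \cite{LT97,Ler95}. We say that a function generates a circle action if a positive multiple of it does.

\subsection{Background on polarizations}
A \textbf{Hodge structure} on a graded real algebra $A$ is a multiplicative decomposition $A^k\otimes\C=\bigoplus_{p+q=k}A^{p,q}$, with $p,q\geq0$ and $\overline{A^{p,q}}=A^{q,p}$. A class is \textbf{diagonal} if it is a sum of classes of types $(k,k)$. When the cohomology of a compact symplectic orbifold is given a Hodge structure, we always require the symplectic class to be of type $(1,1)$.

\begin{definition}
Let $X$ be a compact symplectic orbifold of dimension $2m$, with a Hodge structure on $H^*(X)$. A real $(1,1)$-class $L$ is \textbf{polarizing} if
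\[
i^{p-q}(-1)^{k(k-1)/2}\int_X a\,\bar a\,L^{m-k}>0
\]
whenever $k=p+q\leq m$ and $0\neq a\in H^{p,q}$ is primitive, that is, $L^{m-k+1}a=0$. We call $X$ \textbf{polarized} if its symplectic class is polarizing.
\end{definition}

These are the Hodge--Riemann relations. They imply hard Lefschetz, since a class in the kernel of $L^{m-k}$ would violate them. K\"ahler orbifolds are polarized \cite{Bai56}, and so are products of polarized orbifolds.

It is convenient to work with one \textbf{row} at a time. Fix $e\geq0$, put $n=m-e$ and $A_j=H^{j+e,j}$, and consider the Hermitian forms
\[
\langle a,b\rangle=i^e(-1)^{e(e-1)/2}\int_X a\bar b,\qquad q_j=\langle L^{n-2j}\,\cdot\,,\cdot\,\rangle|_{A_j}\quad(j\leq n/2).
\]
By the Lefschetz decomposition, $L$ is polarizing if and only if, in every row, each $q_j$ is non-degenerate of signature
\begin{equation}\label{eq:sig}
\sum_{i\leq j}(-1)^i(\dim A_i-\dim A_{i-1}).
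\end{equation}
So the condition is open, also under small changes of the algebra structure. At a boundary point of the set of polarizing classes some $q_j$ is degenerate.

The next theorem is due to Kashiwara and Kawai \cite[Proposition 1.2.2]{KK87}; see also \cite[Proposition 3.6]{LS26}. We include a proof, which is a form of Griffiths' curvature computation.

\begin{theorem}\label{thm:KK}
Every component of the set of polarizing classes is convex.
\end{theorem}
\begin{proof}
Fix a row. Let $B_L=\langle e^L\cdot,\cdot\rangle$, and let $G_j(L)$ be its Gram matrix on $A_{\leq j}=A_0\oplus\dots\oplus A_j$. Suppose that $L$ is polarizing. The strings $a,La,\dots,L^da$ generated by an orthogonal basis of primitive classes are mutually $B_L$-orthogonal. On a string the Gram matrix is $\langle L^da,a\rangle$ times the matrix $(1/(d-i-i')!)$, whose leading minor of size $k+1$ is $(-1)^{k(k+1)/2}\prod_{i=0}^k i!/(d-i)!$. Hence $B_L$ is non-degenerate on $A_{\leq j}$, and definite of sign $(-1)^j$ on the orthogonal complement $V_j$ of $A_{\leq j-1}$ in $A_{\leq j}$. The same basis shows that, for $j\leq n/2$, $|\det G_j|$ is a constant multiple of $\prod_{i\leq j}|\det q_i|$.

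Let $E$ be a real $(1,1)$-class and $\Pi$ the orthogonal projection onto $A_{\leq j}$. Then
\[
\frac{d^2}{dt^2}\Big|_{0}\log|\det G_j(L+tE)|=\operatorname{tr}\big(\Pi E(1-\Pi)E\,\Pi\big)
=\sum_v\frac{B_L(v',v')}{B_L(v,v)}\leq0,
\]
where $v$ runs over an orthogonal basis of $V_j$ and $v'=(1-\Pi)Ev\in V_{j+1}$. So the sum over all rows of $\log|\det G_{\lfloor n/2\rfloor}|$ is locally concave on the set of polarizing classes, and it tends to $-\infty$ at the boundary. Therefore a limit of segments in this set lies in it as soon as its endpoints do. For fixed $L_0$, the set of $L$ such that $[L_0,L]$ consists of polarizing classes is thus open and closed in the component of $L_0$.
\end{proof}

\subsection{Cuts and blow-ups}
Let $\ell$ be a function on an open subset of $X$ that generates a circle action, and let $b$ be a regular value with $\{\ell\leq b\}$ compact. Symplectic cutting gives orbifolds $X_{\geq b}$ and $X_{\leq b}$ with a common divisor $X_b$. There is a collapsing map
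\[
c:X\to X'=X_{\geq b}\cup_{X_b}X_{\leq b}.
\]
The two symplectic classes define a class $L$ on $X'$ with $c^*L=[\omega]$, as one sees by making the forms basic in a collar of $\{\ell=b\}$.

Suppose that the four spaces have Hodge structures. We call the cut \textbf{compatible} if the restrictions to $X_b$ are morphisms, $H^*(X_{\leq b})\to H^*(X_b)$ is onto, and every class of type $(p,q)$ on $X$ is the pull-back of a pair of classes of type $(p,q)$ that agree on $X_b$. The following is the simplest case of the argument for semistable degenerations in \cite{GN90}.

\begin{lemma}\label{lem:cut}
If the cut is compatible and $X_{\geq b}$, $X_{\leq b}$ and $X_b$ are polarized, then so is $X$.
\end{lemma}
\begin{proof}
By Mayer--Vietoris, $H^*(X')$ is the algebra of pairs that agree on $X_b$. The map $c^*$ is onto and preserves integrals. So its kernel is the radical of the intersection pairing, and is bigraded. The Leray sequence of $c$ identifies this kernel with the image of an $H^*(X')$-linear map $\gamma:H^{*-2}(X_b)\to H^*(X')$.

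Let $0\neq a\in H^{p,q}(X)$ be primitive, of degree $k\leq m$, and let $\tilde a$ be a lift of type $(p,q)$. Then $L^{m-k+1}\tilde a=\gamma(z')$ for some $z'\in H^{2m-k}(X_b)$. By hard Lefschetz on $X_b$ we have $z'=L^{m-k+1}z$ with $z\in H^{k-2}(X_b)$. The $(p,q)$-component of $\tilde a-\gamma(z)$ is thus a lift of $a$ whose two entries are primitive. The Hodge--Riemann integral of $a$ is the sum of theirs, and so is positive.
\end{proof}

Now suppose that $\ell$ has minimum $0$, attained along $Z$, and let $\delta>0$ be small. We may treat the components of $Z$ one at a time, so let $Z$ have constant complex codimension $d$. Then $X_{\geq\delta}$ is a weighted blow-up of $X$ along $Z$. With $\xi$ a suitable negative multiple of the class of the exceptional divisor, its symplectic class is $[\omega]+\delta\xi$, and
\begin{equation}\label{eq:blowup}
H^*(X_{\geq\delta})=H^*(X)\oplus\bigoplus_{i=1}^{d-1}\xi^iH^*(Z).
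\end{equation}
The integral of $\xi^iz$ vanishes for $0<i<d$, and equals $-\lambda\int_Zz$ for $i=d$, where $\lambda>0$. We call the blow-up \textbf{compatible} if \eqref{eq:blowup} is a decomposition of Hodge structures, with $\xi$ of type $(1,1)$. The next lemma is proved by a standard rescaling; compare \cite{AHK18,Cav07}.

\begin{lemma}\label{lem:blowup}
If the blow-up is compatible and $X$ and $Z$ are polarized, then so is $X_{\geq\delta}$ for all small $\delta$.
\end{lemma}
\begin{proof}
For $d=1$ this is openness, so let $d\geq2$. Compute $q_j$ after multiplying the $i$-th summand of \eqref{eq:blowup} by $\delta^{i-d/2}$. The block of $H^*(X)$ tends to the form $q_j$ of $X$, and its pairings with the other summands are $O(\delta^{d/2})$. The pairing of $\xi^iz$ with $\xi^{i'}z'$ tends to
\[
-\lambda\binom{n-2j}{d-i-i'}\big\langle[\omega]^{\,n-2j-d+i+i'}z,z'\big\rangle_Z .
\]
This is $-\lambda$ times the form $q_{j-1}$ of the polarized space $Z\times\C P^{d-2}$, if $\xi^iz$ is matched with $h^{i-1}z$ for the hyperplane class $h$. So the limit is non-degenerate, and its signature is \eqref{eq:sig}.
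\end{proof}

\subsection{Small toric bundles}
By a \textbf{toric bundle} over $B$ we mean an orbibundle $E=P\times_G\Phi$. Here $G$ is a product of unitary groups, $P\to B$ is a principal $G$-orbibundle with diagonal Chern classes, and $\Phi$ is a compact toric orbifold with a Hamiltonian $G$-action. Then
\[
H^*(E)=H^*(B)\otimes_{H^*(BG)}H_G^*(\Phi),
\]
and we give this the Hodge structure in which $H^*_G(\Phi)$ is diagonal. Cuts that are made in the fibre are compatible, because all the equivariant cohomology groups involved are even.

\begin{lemma}\label{lem:adiabatic}
Let $L$ be polarizing on $B$, and let $\eta\in H^2_G(\Phi)$ restrict to a K\"ahler class on $\Phi$. Then $L'+\delta\eta$ is polarizing on $E$ for all $L'$ near $L$ and all small $\delta>0$. If $\Phi$ is a product, the same holds with an independent small parameter for each factor.
\end{lemma}
\begin{proof}
A homogeneous basis of $H_G^*(\Phi)$ over $H^*(BG)$ is a basis of $H^*(E)$ over $H^*(B)$. Multiply each basis element of degree $2i$ by $\delta^i$, and divide the integral by $\delta^{\dim_\C\Phi}$. As $\delta\to0$, the algebra, the integral and the class converge to those of the polarized space $B\times\Phi$. For a product, rescale each factor separately.
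\end{proof}

We need a version that is uniform in the shape of the fibre. Let $N=N_1\oplus\dots\oplus N_d$ be a Hermitian orbibundle over $B$. Suppose that the $i$-th factor of $\Tt^d$ acts fibrewise on $N_i$ with positive weights, and that the weight subbundles have diagonal Chern classes. Give a neighbourhood of the zero section the minimal coupling form, with momentum map $s:N\to\R^d_{\geq0}$.

Let $F\subset\R^d_{\geq0}$ be a small polytope, of any dimension, with rational normal directions. Let $C_F$ be the smallest face of the orthant that contains $F$. Reducing $s^{-1}(C_F)$ at the affine hull of $F$, and cutting along the facets of $F$ that are not in $\partial C_F$, gives a space $N_F$. We call $F$ \textbf{regular} if all this is done at regular values. Then $N_F$ is a toric bundle over $B$, and the faces of $F$ are regular too.

\begin{proposition}\label{prop:uniform}
If $B$ is polarized, there is an $\epsilon>0$ such that $N_F$ is polarized for every regular $F$ in the $\epsilon$-ball. The same $\epsilon$ works if $[\omega_B]$ is replaced by a nearby $(1,1)$-class.
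\end{proposition}
\begin{proof}
If $F$ is a point, the fibre of $N_F$ is a product of weighted projective spaces, whose sizes are the non-zero coordinates of the point. Lemma \ref{lem:adiabatic} gives an $\epsilon$ that works for all points. We show by induction on $\dim F$ that it works in general.

Shrink $F$ homothetically towards a point $s^0$ of its relative interior. For a sufficiently small copy $F'$, the space $N_{F'}$ is a toric bundle over $N_{s^0}$ with small fibres, so it is polarized. We can return from $F'$ to $F$ by finitely many steps, each moving one facet outwards without changing the normal fan. All intermediate polytopes are regular. During a step, being polarized is an open condition. It is also preserved in the limit. Indeed, cut a thin slab off the limit polytope along the moving facet. The space of this facet is polarized by induction. The spaces of the slab and of its inner boundary are weighted projective bundles over it with small fibres, so they are polarized by Lemma \ref{lem:adiabatic}. Now apply Lemma \ref{lem:cut}.
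\end{proof}

\section{The polarized part of the momentum polytope}\label{sec:ham}
\subsection{Hodge structures on Hamiltonian spaces}
Let $M$ be a compact connected Hamiltonian $T$-orbifold. A \textbf{Hodge structure on $M$} consists of a Hodge structure on $H^*(S)$ for each component $S$ of $M^T$, subject to two conditions.
\begin{itemize}
\item[(H1)] The Chern classes of the weight subbundles of the normal bundle of $S$ are diagonal.
\item[(H2)] For each component $Z$ of the fixed point set of a subtorus (including $Z=M$), the subalgebra $H_T^*(Z)\subset H^*(Z^T)\otimes H^*(BT)$ is a Hodge substructure. Here $H^*(BT)$ is diagonal.
\end{itemize}
By the Chang--Skjelbred theorem \cite{CS74}, $H^*_T(Z)$ is the intersection of the images of the $H^*_T(Z^H)$, with $H$ running over the codimension-one subtori. So it suffices to check (H2) for the branches. The algebra $H^*(M)=H_T^*(M)/(\ft^*)$ inherits a Hodge structure.

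The Kirwan map $H^*_T(M)\to H^*(M_x)$ at a regular value is onto \cite{Kir84}. Its kernel is spanned by the classes that vanish on all fixed components in some half-space $\langle\mu-x,\zeta\rangle\leq0$, with $0\neq\zeta\in\ft$ \cite{TW03}. This kernel is bigraded, so $H^*(M_x)$ inherits a Hodge structure as well. Applying this to each $Z$ shows that a regular reduction by a subtorus is again a Hamiltonian orbifold with a Hodge structure.

Let $Y$ be a Hamiltonian circle orbifold with a Hodge structure, and $c$ an interior point of its momentum interval. In a normal form around a fixed component $S$ at level $c$, the momentum map is $c+s_+-s_-$, where $s_\pm$ are positive definite quadratic forms on the positive and negative normal bundles. Cut $Y$ by $s_++s_-\geq r_S$ for each such $S$, with $r_S>0$ small. Then $c$ becomes a regular value. We call the reduced space $\widehat Y_c$ a \textbf{partial desingularization}, as in \cite{Kir85}. If $c$ is already regular, then $\widehat Y_c=Y_c$. The equivariant version of \eqref{eq:blowup} gives $\widehat Y_c$ a Hodge structure. It also shows that the cohomology algebra, the Hodge structure and the symplectic class do not depend on the normal form.

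\begin{definition}
We call $Y$ \textbf{polarized at all levels} if its fixed components are polarized and, for each interior $c$, the space $\widehat Y_c$ is polarized for all sufficiently small $r_S$.
\end{definition}

Each branch is a Hamiltonian space for a quotient circle of $T$, so this applies to it. Our general result is the following.

\begin{theorem}\label{thm:main}
Let $T\neq1$ act effectively on a compact connected Hamiltonian manifold $M$ with a Hodge structure. If every branch is polarized at all levels, then (a), (b) and (c) of Theorem \ref{thm:kahler} hold.
\end{theorem}

It will follow by induction from the case of rank two.

\begin{proposition}\label{prop:ranktwo}
Let $W$ be a compact connected Hamiltonian orbifold for a two-torus $T$, with a Hodge structure and a two-dimensional momentum polygon $\Delta$. If every branch is polarized at all levels, then so is every regular reduction of $W$ by a circle in $T$.
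\end{proposition}

Until the end of its proof, $W$ is as in this proposition. Every fixed component lies in a branch, and hence is polarized.

\subsection{Cutting functions}
Around each fixed component $S$ choose a normal form. Group the weights by the rays that they span, and label each ray by its primitive vector $\alpha$. Then
\[
\mu=\mu(S)+\pi(s),\qquad \pi(s)=\sum_\alpha s_\alpha\alpha,
\]
where $s_\alpha\geq0$ is a quadratic form on the subbundle belonging to $\alpha$. The $s_\alpha$ generate commuting circle actions. Write $C$ for the orthant in which $s$ takes values, $K=\ker\pi$, and $P_y=C\cap\pi^{-1}(y)$.

Let $Y$ be a branch, fixed by the circle with generator $\zeta_Y$. In a normal form around $Y$,
\[
\langle\mu,\zeta_Y\rangle-\langle\mu(Y),\zeta_Y\rangle=s_+-s_-.
\]
Put $\ell_Y=s_++s_-$. By the relative version of the normal form theorem, we can choose this normal form to extend those around the fixed components of $Y$. Near such a component we then have $\ell_Y=\sum_\alpha|\langle\alpha,\zeta_Y\rangle|s_\alpha$.

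A \textbf{cutting function} is either some $\ell_Y$, with \textbf{centre} $Y$, or a combination $\sum c_\alpha s_\alpha$ with positive rational coefficients, with centre $S$. It is defined on a tube around its centre, vanishes exactly on the centre, and generates a circle action. Distinct branches meet only in fixed components, so all cutting functions commute if the tubes are thin.

Consider a polyhedron cut out of $P_y$ by inequalities $\ell_j\geq r_j$. We call it \textbf{regular} if at each of its points the constraints that hold with equality, including the $s_\alpha\geq0$, are linearly independent on $K$. This says that the corresponding reduction and cuts are regular near $S$.

Fix an interior point $x_0$ of $\Delta$. Let $\mathcal Y$ be the set of branches $Y$ with $x_0$ in the relative interior of $\mu(Y)$. The next lemma is what allows us to compare the different chambers around $x_0$.

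\begin{lemma}\label{lem:fan}
There is a finite set $J(x_0)$ of cutting functions, consisting of the $\ell_Y$ with $Y\in\mathcal Y$ and of functions centred at the fixed components over $x_0$, and there are numbers $\theta_j>0$, with the following property. For each fixed component $S$ over $x_0$, the polyhedra
\[
P_y\cap\big\{\ell_j\geq\min\nolimits_{P_y}\ell_j+\delta\theta_j\big\}\qquad(y\in\ft^*,\ \delta>0)
\]
are regular and all have the same normal fan. Here $j$ runs over the members of $J(x_0)$ whose centre contains $S$.
\end{lemma}
\begin{proof}
Since $x_0$ is interior, $\pi(C)=\ft^*$ at each such $S$. Choose finitely many non-zero $y_k$ that represent, for all these $S$, all normal fans of the $P_y$ with $y\neq0$. Consider the Minkowski sum
\[
Q_0=\sum_k(P_{y_k}+P_{-y_k})\subset P_0\setminus\{0\}.
\]
Its recession cone is $P_0$, and its normal fan refines that of every $P_y$.

The normal of a bounded facet of $Q_0$ is positive on $P_0\setminus\{0\}$. By Farkas' lemma it is the restriction of a cutting function centred at $S$. An unbounded facet gives a facet of $Q_0+\R v$ for some $0\neq v\in P_0$. Now $P_y+\R v$ is defined in $\pi^{-1}(y)$ by the inequalities $s_\alpha\geq0$ for which $v_\alpha=0$. There are two cases.

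If the support of $v$ spans $\ft^*$, these coordinates are independent on $K$, and $Q_0+\R v$ is defined by the same inequalities. Otherwise the support is a pair $\pm\alpha$, which belongs to some $Y\in\mathcal Y$. The other coordinates are then subject only to $s_+-s_-=\langle y,\zeta_Y\rangle$. Adding over $y=\pm y_k$, we see that $Q_0+\R v$ is defined by their non-negativity and by
\[
\ell_Y\geq2\sum_k|\langle y_k,\zeta_Y\rangle|.
\]
This bound is positive, and it does not depend on $S$.

So $Q_0$ is cut out of $P_0$ by inequalities $\ell_j\geq\theta_j>0$ of the required kind, each defining a facet. For $Y\in\mathcal Y$ containing no fixed component over $x_0$, take any $\theta_Y>0$. The inequalities remove all points of $P_0$ whose support does not span $\ft^*$. Hence a small generic change of the $\theta_j$ gives a regular polyhedron $Q$, whose normal fan refines that of $Q_0$.

It follows that $P_y+\delta Q$ has the normal fan of $Q$. We check that it is the polyhedron in the statement. If $s_\alpha>0$ on $Q$, then also on $P_y+\delta Q$. If $s_\alpha$ vanishes at some $v\in Q$, then it vanishes somewhere on $P_y$: take a solution of $\pi(s)=y$ supported in the support of $v$, and add a large multiple of $v$. Thus $P_y+\delta Q$ is defined by the stated inequalities, with the same sets of active constraints as $Q$.
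\end{proof}

Let $J$ be a finite family of cutting functions that contains every $\ell_Y$, every $\ell_S=\sum_\alpha s_\alpha$, and every $J(x_0)$. This is possible because only finitely many $x_0$ are images of fixed components.

\subsection{Truncations}
Let $\tau:T^*\Tt^J\to\R^J$ be the projection. Restrict $W\times T^*\Tt^J$ to $\{|\tau_j|<\epsilon_0\}$ for a small $\epsilon_0$, and cut it by the conditions $\ell_j-\tau_j\geq0$. The result is a Hamiltonian $T\times\Tt^J$-orbifold $\mathcal W$, whose momentum map $(\mu,\tau)$ is proper over $\ft^*\times(-\epsilon_0,\epsilon_0)^J$. At a regular value $(x,\br)$ its reduced space is the \textbf{truncation}
\[
X(x,\br),
\]
obtained from $\mu^{-1}(x)/T$ by the cuts $\ell_j\geq r_j$. A negative $r_j$ imposes no condition. If all $r_j$ are positive and generic, then $(x,\br)$ is regular, even if $x$ is a singular value of $\mu$. All thresholds below are small compared with $\epsilon_0$.

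The following spaces will be called \textbf{pieces} of $X=X(x,\br)$, of size $b$:
\begin{itemize}
\item the spaces $X_{\leq b}$ and $X_b$, for a function $\ell_j$ and a regular value $b$;
\item the minimum set of a function $\ell_j$ centred at a fixed component, if the minimum is at most $b$;
\item the loci $s_-=0$ and $s_+=0$ near a branch $Y$, if $\ell_Y\leq b$ on them.
\end{itemize}

\begin{lemma}\label{lem:hodge}
Truncations and pieces have natural Hodge structures, constant along connected sets of regular parameters. These agree with the Hodge structures of toric bundles where both are defined. Cuts by the $\ell_j$ are compatible, and so are blow-ups along minimum sets that are pieces.
\end{lemma}
\begin{proof}
For $I\subset J$, let $Z_I$ be the intersection of the centres of the $\ell_j$ with $j\in I$, and put $Z_\emptyset=W$. Stratify $\mathcal W$ by the set $I$ of indices with $\tau_j=\ell_j$. The stratum of $I$ retracts equivariantly onto $Z_I\times\Tt^{J\setminus I}$. Its equivariant cohomology is therefore $H_T^*(Z_I)[u_j:j\in I]$, and its normal Euler class is $u_I=\prod_{j\in I}u_j$. This is not a zero divisor, so the Gysin sequences split. Hence the equivariant cohomology of $\mathcal W$ is
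\[
R=\bigoplus_I u_I\,H_T^*(Z_I)[u_j:j\in I],
\]
the algebra of families of classes on the $Z_I$ that match under restriction and setting $u_j=0$. It has a Hodge structure with the $u_j$ of type $(1,1)$. The computation is unchanged if $\epsilon_0$ is decreased.

We may perturb $\br$ to a regular value of $\tau$. Let $W_\br=\tau^{-1}(\br)/\Tt^J$, a compact Hamiltonian $T$-orbifold. Kirwan's theorem applies to the preimage of a ball centred at $\br$. Choosing the ball to contain a cube around $0$ that contains $\br$, we find that $R\to H_T^*(W_\br)$ is onto. Each fixed component of $W_\br$ is a toric bundle over a fixed component of $W$, and the map from $R$ to its equivariant cohomology is a morphism. By injectivity of restriction to the fixed points, $H_T^*(W_\br)$ is a Hodge substructure of $H_T^*(W_\br^T)$. Reducing by $T$ and using \cite{TW03} as before, we conclude that $H^*(X(x,\br))$ is the quotient of $R$ by a bigraded ideal.

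For a piece, replace $W$ by the tube, or by the subbundle of it, in which the piece lies. Impose an upper bound or an equation on $\ell_j$ by adding one more index, with the condition $\tau\geq\ell_j$ or $\tau=\ell_j$. The same argument applies. In both cases the algebra is that of the tube with one polynomial variable adjoined, so $H^*(X_{\leq b})\to H^*(X_b)$ is onto. When a piece is a toric bundle, its algebra is generated by classes from the base and classes of type $(1,1)$, so the two Hodge structures agree.

Finally, describe a cut or blow-up of $X$ by listing $\ell_j$ once more, with a new variable $u$. An element $a$ of the algebra of $X$ defines classes on $X_{\geq b}$ and $X_{\leq b}$ that agree on $X_b$ and pull back to the class of $a$. This shows that cuts are compatible. In \eqref{eq:blowup}, the first summand is the image of the elements without $u$. The $i$-th summand is spanned by images of homogeneous elements $u^ia$, with $a$ in the algebra of the tube, which maps onto $H^*(Z)$. So blow-ups are compatible.
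\end{proof}

The next lemma is where the hypothesis on the branches is used.

\begin{lemma}\label{lem:pieces}
There is an $\epsilon>0$ such that, for all $x$, all pieces with $r_j<\epsilon$ for every $j$ and of size less than $\epsilon$ are polarized.
\end{lemma}
\begin{proof}
A piece in the tube of a fixed component $S$ is a space $N_F$ over $S$, because there all the functions involved are linear in $s$. By Proposition \ref{prop:uniform}, all such spaces are polarized if they lie within some distance $\epsilon_1$ of $S$.

Now consider pieces $P$ in the tube of a branch $Y$. By compactness it suffices to find $\epsilon$ for $x$ near a given $x_0\in\mu(Y)$. If $x_0$ is an endpoint of $\mu(Y)$, then $P$ lies close to a fixed component and we are done. Otherwise fix $r\ll\epsilon_1$ so small that the cuts $\ell_S\geq r$, at the fixed components $S\subset Y$ over $x_0$, give a polarized partial desingularization $\widehat Y$ of $Y$ at $x_0$. Take $\epsilon$ and $|x-x_0|$ much smaller than $r$, and cut $P$ along each $\ell_S=r$.

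The parts $\ell_S\leq r$ and $\ell_S=r$ are polarized by the first paragraph. On the remaining part, all cuts other than those by $\ell_Y$ and the $\ell_S$ are inactive. Reduce first by a circle complementary to the stabilizer of $Y$, and then apply the normal form theorem to $(s_+,s_-)$. This identifies the remaining part with a space $N_F$ over $\widehat Y$. Here $F$ is a point or a segment of size at most $\epsilon$, and the class of the base is close to that of $\widehat Y$. So this part is polarized by Proposition \ref{prop:uniform}, once $\epsilon$ and $|x-x_0|$ are small. Lemma \ref{lem:cut} shows that $P$ is polarized.
\end{proof}

Fix this $\epsilon$. We call $(x,\br)$ \textbf{polarized} if it is a regular value, all $r_j<\epsilon$, and $X(x,\br)$ is polarized. This is an open condition.

\begin{lemma}\label{lem:monotone}
If $(x,\br')$ is polarized, $(x,\br)$ is regular, and $r_j\leq r_j'$ for all $j$, then $(x,\br)$ is polarized.
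\end{lemma}
\begin{proof}
Increase $\br'$ slightly and generically. By Sard's theorem, $X(x,\br')$ is then obtained from $X(x,\br)$ by successive regular cuts $\ell_j\geq r'_j$. At each step the part that is cut off and the dividing divisor are pieces. Apply Lemmas \ref{lem:pieces} and \ref{lem:cut}, starting from the last cut.
\end{proof}

\subsection{Convexity and proof of the main theorem}
Let $G$ be the set of interior points $x$ of $\Delta$ such that $(x,\br)$ is polarized for some $\br$. It is open.

\begin{proposition}\label{prop:local}
Every interior point $x_0$ of $\Delta$ has a convex open neighbourhood $U$ such that the components of $G\cap U$ are convex.
\end{proposition}
\begin{proof}
For $j\in J(x_0)$ and $x$ near $x_0$, let $h_j(x)$ be the minimum of $\ell_j$ on $\mu^{-1}(x)$. It equals $\min_{P_{x-x_0}}\ell_j$ at each fixed component over $x_0$ in the centre of $\ell_j$. For $\ell_j=\ell_Y$ it equals $|\langle x-x_0,\zeta_Y\rangle|$. So $h_j$ is continuous and vanishes at $x_0$. Define $\br(x,\delta)$ by
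\[
r_j=h_j(x)+\delta\theta_j\quad(j\in J(x_0)),\qquad r_j=-\epsilon\quad(j\notin J(x_0)).
\]
Let $\Omega$ be the convex hull of the points $(x,\br(x,\delta))$, for $x$ in a small ball $U$ around $x_0$ and $0<\delta<\delta_0$. Take $U$ and $\delta_0$ so small that all thresholds are less than $\epsilon$.

We claim that $\Omega$ consists of regular values. Near a fixed component over $x_0$, a convex combination of parameters gives the Minkowski combination of the polyhedra in Lemma \ref{lem:fan}. This has the same normal fan, and is regular. Near the rest of a branch $Y\in\mathcal Y$, regularity follows from $r_Y>|\langle x-x_0,\zeta_Y\rangle|$, which is a convex condition. Everywhere else on $\mu^{-1}(U)$ the action is locally free and no cut is made. This proves the claim. By the Duistermaat--Heckman theorem, the truncations over $\Omega$ are all identified with one orbifold $\widetilde X$, and their symplectic classes are given by an affine map $\Omega\to H^{1,1}(\widetilde X)$.

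Next let $x\in G\cap U$, with $(x,\br)$ polarized. We can arrange that $r_j>h_j(x)$ for all $j\in J(x_0)$, treating one $j$ at a time. If the minimum of $\ell_j$ on $X(x,\br)$ exceeds $h_j(x)$, then we can increase $r_j$ beyond $h_j(x)$ without changing the space. Otherwise the minimum set is a piece, and we apply Lemmas \ref{lem:pieces} and \ref{lem:blowup}. We can also assume that all $r_j\geq-\epsilon$. By openness and Lemma \ref{lem:monotone}, $(x',\br(x',\delta))$ is now polarized for all $x'$ near $x$ and all small $\delta$.

Let $\gamma$ be a path in $G\cap U$. By compactness there is a single $\delta$ such that $(\gamma(t),\br(\gamma(t),\delta))$ is polarized for all $t$. The symplectic classes of the two endpoints thus lie in one component of the set of polarizing classes of $\widetilde X$. By Theorem \ref{thm:KK}, the segment in $\Omega$ between these endpoints consists of polarized parameters. Its projection $[\gamma(0),\gamma(1)]$ therefore lies in $G$.
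\end{proof}

\begin{theorem}\label{thm:convex}
The components of $G$ are convex, and $G$ is the whole interior of $\Delta$.
\end{theorem}
\begin{proof}
For the first claim we follow \cite{Mol26}. Let $\gamma$ be a path in $G$, and put $\Gamma(s,t)=(1-s)\gamma(0)+s\gamma(t)$. Suppose that $\Gamma$ leaves $G$. Take the least $t_0$, and then the least $s_0$, with $x_0=\Gamma(s_0,t_0)\notin G$. Then $t_0>0$ and $0<s_0<1$. Choose $U$ as in Proposition \ref{prop:local}, and let $\eta>0$ be small. The set $\Gamma([s_0-\eta,s_0+\eta]\times[t_0-\eta,t_0))$ and the point $\Gamma(s_0-\eta,t_0)$ lie in one component $G'$ of $G\cap U$. The point $\Gamma(s_0+\eta,t_0)$ lies in the closure of $G'$. As $G'$ is open and convex, it contains the midpoint $x_0$ of these two points. This is a contradiction.

The preimage of an edge of $\Delta$ is a branch $Y$. For $x$ close to that edge, $\ell_Y$ is small on all of $\mu^{-1}(x)$, so every regular truncation at $x$ is a piece. By Lemma \ref{lem:pieces}, $G$ contains all interior points near $\partial\Delta$. In particular it contains the boundary of every slightly shrunken copy of $\Delta$. This boundary is connected, so $G$ contains its convex hull.
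\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ranktwo}]
A regular reduction of $W$ by a circle corresponds to a line in $\ft^*$ that is transverse to the images of the branches and misses the images of the fixed components. Its fixed components are regular reductions of branches, so they are polarized.

Let $x$ be an interior point of $\Delta$ on the line. By Theorem \ref{thm:convex}, some $(x,\br')$ is polarized. By regularity, $X(x,\br')$ avoids every branch that meets $\mu^{-1}(x)$, so we may take $r'_Y>0$ for those branches. The partial desingularizations at $x$ are the spaces $X(x,\br)$ with $r_Y>0$ small for those branches and all other thresholds negative. They are polarized by Lemma \ref{lem:monotone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove, by induction on $k=\dim T$, that every regular reduction of $M$ by a codimension-one subtorus $T'$ is polarized at all levels. For $k=1$ this is the hypothesis.

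Let $k\geq2$. The critical values of the momentum map of $T'$ lie in finitely many compact polytopes of positive codimension. A generic rational line through the given regular value is transverse to all of them. It determines a codimension-two subtorus $T''\subset T'$ and a regular reduction $W=M\sslash T''$, of which $M\sslash T'$ is a regular circle reduction. Each branch of $W$ is a regular reduction $Z\sslash T''$, where $Z$ is a component of the fixed point set of a circle. The torus that acts effectively on $Z$ has dimension $k-1$, the image of $T''$ has codimension one in it, and the branches of $Z$ are branches of $M$. By induction the branches of $W$ are polarized at all levels, and Proposition \ref{prop:ranktwo} completes the step.

Every regular value of $\mu$ lies on a rational line that is regular in this sense. This proves (b).

For (a), enlarge $T$ by a trivially acting circle if $k=1$. Choose a basis $\chi_1,\dots,\chi_k$ of the character lattice with no $\chi_i$ proportional to a weight of $M$. Let $T$ act on $M'=M\times(S^2)^k$, rotating the $i$-th sphere through $\chi_i$. The branches of $M'$ are copies of the branches of $M$ and of the spaces $S\times S^2$, with $S$ a fixed component. So they are polarized at all levels. If the spheres are large and their momentum intervals are centred at $0$, then the reduced space of $M'$ at $0$ is $(M,\omega)$, with its Hodge structure. Now apply (b) to $M'$.

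For (c) we argue as in \cite{Gra96}. On a chamber the density is a constant multiple of $\int\omega_x^m$, where $[\omega_x]$ is an affine family of $(1,1)$-classes. The Hodge--Riemann relations on $H^{1,1}$ make its logarithm concave there. Across an interior wall, a stratum with positive and negative normal bundles of ranks $a,b\geq1$ changes the density by a term whose leading part is a positive multiple of $(-1)^bt^{a+b-1}$, where $t$ is the distance past the wall \cite{GLS96,Gra96}. So the density is continuous and its first derivative can only jump downwards. It is therefore log-concave along generic lines, and by continuity along all lines.
\end{proof}

\section{Applications}\label{sec:app}
It remains to check the hypothesis of Theorem \ref{thm:main} in each case.

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Give each fixed component its K\"ahler Hodge structure. A weight subbundle of its normal bundle is tangent to a branch, and hence holomorphic. This gives (H1). For a branch $Y$, restriction from $H^*_T(Y)$ to $H^*_T(Y^T)$ is induced by holomorphic maps between the K\"ahler approximations of the Borel spaces. It is thus a morphism of Hodge structures, which gives (H2).

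The circle action on $Y$ is holomorphically linearizable near each fixed point. Give a coordinate of weight $a$ the order $|a|$. Equivariant changes of coordinates preserve the resulting filtration of the local ring. So the weighted blow-up that defines $\widehat Y_c$ can be carried out holomorphically. The class $\xi$ is relatively ample, so for small sizes the symplectic class of the blow-up contains an invariant K\"ahler form. Its regular reductions are K\"ahler orbifolds, and the Kirwan map is a morphism for their usual Hodge structures. Hence $Y$ is polarized at all levels.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:applications}]
(i) The fixed components are points and surfaces, and the branches have dimension at most four. If all fixed surfaces are spheres, take all classes to be diagonal. The reduced spaces of the branches are then points or topological spheres, and so are polarized.

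Suppose that some fixed surface has positive genus. By the normal form theorem, each fixed surface is the preimage of a vertex of $\Delta$, and each four-dimensional branch is the preimage of an edge. In a four-dimensional Hamiltonian circle manifold with a fixed surface of positive genus, both extrema are surfaces of that genus. Their first cohomology groups are identified with that of the manifold and with those of all reduced spaces, preserving intersection forms up to positive factors \cite{Kar99}. The edge graph of $\Delta$ is connected, so every vertex gives such a surface $S$. By Morse theory $H^1(M)\cong H^1(S)$, and all these intersection forms define the same symplectic form on $H^1(M)$, up to positive factors.

Choose a weight one Hodge structure on $H^1(M)$ polarized by this form, and let the even classes of the fixed components be diagonal. For a four-dimensional branch $Y$, the odd part of $H_T^*(Y)$ is generated over $H^*(BT)$ by $H^1(M)$ and its product with the equivariant symplectic class. So (H2) holds, and the reduced surfaces are polarized. The other branches are spheres.

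(ii) Take all classes to be diagonal. The branches have dimension at most six, and their partial desingularizations have only even cohomology. In dimension at most two these are polarized. In dimension four they are polarized exactly when $b^+=1$. Near the minimum of a six-dimensional branch the reduced space is a weighted projective plane, which has $b^+=1$. At a critical level, the partial desingularization is diffeomorphic to a weighted blow-up, along points and curves, of the reduced space on either side. Such blow-ups do not change $b^+$. So $b^+=1$ at all levels.

(iii) Let $K$ be the group. Multiplicity-free means that the momentum map induces an injection $M/K\to\mathfrak k^*/K$. Let $T'\subset T$ be a subtorus with centralizer $L$, and let $Y$ be a component of $M^{T'}$. The momentum map sends $Y$ into $\mathfrak l^*$, with constant $\ft'$-component. The $T'$-fixed points of a $K$-orbit form finitely many $L$-orbits. Hence $Y/L\to\mathfrak l^*/L$ is finite-to-one, and
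\[
\dim Y\leq\dim(L/T')+\operatorname{rank}(L/T').
\]
For $T'=T$ this shows that $M^T$ is finite. For $T'$ of codimension one it gives $\dim Y\leq4$. So (ii) applies.
\end{proof}

\end{document}
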